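\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}

\def\eps{\varepsilon}
\def\CC{\mathcal{C}}
\def\FF{\mathcal{F}}
\def\PP{\mathcal{P}}
\def\QQ{\mathcal{Q}}
\def\Mf{\mathfrak{M}}
\def\Uf{\mathfrak{U}}

\title{Definable grids and the dimension of thin graphons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\tableofcontents

\begin{abstract}
Lov\'asz and Szegedy attached a finite dimension to every nontrivial
hereditary property of bigraphs and asked for its combinatorial meaning.
We prove that the dimension can exceed $1$ only if the bigraphs define
arbitrarily large two-dimensional grids in first-order logic. In the
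language of model theory, every dp-minimal structure has VC density one.
This answers a question of Aschenbrenner, Dolich, Haskell, Macpherson and
Starchenko. As a consequence, all graphs defined on the elements of such a
structure have ultra-strong regularity partitions with error $\eps$ and
$\eps^{-1-o(1)}$ classes.
\end{abstract}

\section{Introduction}

The rows of a bigraphon form a metric space under the $L_1$ distance.
Lov\'asz and Szegedy \cite{LSz} proved that this space is compact and
finite dimensional when some induced sub-bigraph is excluded. They deduced
a regularity lemma with polynomially many classes; see also
\cite{AFN,FPS}. Their theorem assigns a dimension to each nontrivial
hereditary property of bigraphs, and they asked what this number means
combinatorially \cite[Section 4.4]{LSz}.

In finite terms, the dimension of the row space is the exponent $d$ for
which the rows can have about $n^d$ different traces on $n$ columns. This
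exponent is also called the \emph{VC density}. It is hard to determine. It
takes every rational value in $[1,2]$ already for finitely many excluded
bigraphs, as one sees by applying \cite{BC} to the incidence bigraphs of
edges and vertices. Even for one excluded bigraph it is not always
attained by product constructions \cite{ASW}.

There is one obvious cause of superlinear growth. If $t^2$ rows form a
grid, and $2t$ tests recognize the two coordinates of a row, then the
number of traces is quadratic. Our main result says that this is the only
cause, once tests may be given by first-order formulas: \emph{if the rows
of a definable bigraph have $n^{1+\eps}$ traces on $n$ columns, for a fixed
$\eps>0$ and arbitrarily large $n$, then arbitrarily large grids are
definable.}

Structures without large definable grids are called \emph{dp-minimal}
\cite{OU,DGL}. They form one of the basic classes of tame structures,
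including the real, complex and $p$-adic fields. Aschenbrenner, Dolich,
Haskell, Macpherson and Starchenko \cite{ADHMS} proved almost linear
bounds in several of these examples, and raised the question whether
dp-minimality alone gives VC density one. The relation between grids and
VC density is also asked about in \cite{KOU}. Guingona and Hill \cite{GH}
proved the linear bound when the columns form an indiscernible sequence.
For arbitrary columns, to our knowledge, no bound on the exponent
independent of the defining formula was known.

The closest results in graph theory are the almost linear bounds for
nowhere dense classes \cite{PST}, for monadically stable classes
\cite{DEMMPT}, and for monadically dependent classes \cite{DMMPT}. All
these classes are dp-minimal \cite{BL}, so their bounds follow from our
theorem. Their hypotheses survive when the vertices are colored, and so one
can quantify over the finite set of rows under study. Dp-minimality does
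not survive coloring: a field with one extra color can define all finite
graphs. Our quantifiers must range over the whole structure, and this is
the main difficulty.

The proof is given in Section \ref{MAIN}. From many traces we obtain a
graph of polynomial degree whose vertices are columns and whose edges
carry rows. We show that a small family of definable sets cannot cut up
the edges of this graph, with a notion of ``small'' that does not depend
on the defining formula. Hence the rows concentrate on one generically
stable type. A study of this type shows that the balls of bounded radius
in the graph lie in negligible definable sets. Few balls cover many of the
edges, which is a contradiction. Section \ref{REG} gives the consequences
for graphons and regularity partitions.

\section{Preliminaries}\label{PRELIM}

\subsection{Traces}

A \emph{point} of a structure is a single element, and a \emph{parameter}
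is a finite tuple of elements. We regard a formula $\varphi(x;y)$, where
$x$ is a single variable, as a $0$-$1$ valued function. It defines a
bigraph whose rows are the points and whose columns are the parameters.
The \emph{trace} of $x$ on a set $A$ of parameters is the function
$a\mapsto\varphi(x;a)$ on $A$. The point $x$ \emph{separates} $a$ from
$a'$ if $\varphi(x;a)\ne\varphi(x;a')$.

A family of VC-dimension at most $d$ on $N\ge2$ elements has at most
$N^d+1$ members.If the ground set carries a probability measure and $0<\delta<1/2$, then
the following hold, with constants depending only on $d$
\cite{VC,HW,Hau}.
\begin{enumerate}
\item[(V1)] There is a set of $O(\delta^{-1}\log\delta^{-1})$ elements
such that any two members agreeing on it differ in measure at most
$\delta$.
\item[(V2)] There are $O(\delta^{-d})$ members such that every member
differs from one of them in measure at most $\delta$.
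\item[(V3)] There is a list of $O(1)$ elements in which every member has
frequency within $1/3$ of its measure.
\end{enumerate}

\subsection{Grids and dp-minimality}

A \emph{$t$-grid} for formulas $\varphi(x;y)$ and $\theta(x;z)$ consists of
parameters $a_1,\dots,a_t$ and $c_1,\dots,c_t$, and points $x_{ij}$
$(1\le i,j\le t)$, such that
\[
\varphi(x_{ij};a_{i'})\iff i=i',\qquad \theta(x_{ij};c_{j'})\iff j=j'.
\]
A class of structures in a common language is \emph{dp-minimal} if no pair
of formulas has arbitrarily large grids in its members. For a single
structure this is the usual definition. Ultraproducts of members of a
dp-minimal class are dp-minimal.

Let $\Uf$ be a sufficiently saturated dp-minimal structure. Subsets of
$\Uf$ are small relative to its saturation, and we write $Bc$ for the set
$B$ together with the entries of $c$. An infinite sequence is
\emph{indiscernible over $B$} if all its increasing tuples of a given
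length satisfy the same formulas over $B$. Sequences are \emph{mutually
indiscernible over $B$} if each is indiscernible over $B$ and the others.
We use the following facts; see \cite[Chapters 2 and 4]{Sim}, and
\cite{KOU} for (D2) with $m>1$.
\begin{enumerate}
\item[(D1)] Every formula has finite VC-dimension, for every partition of
its variables into two groups.
\item[(D2)] If $m+1$ sequences are mutually indiscernible over $B$, and
$c$ is a tuple of $m$ points, then one of the sequences is indiscernible
over $Bc$.
\end{enumerate}

Given finitely many infinite sequences, Ramsey's theorem and compactness
provide mutually indiscernible sequences over $B$, of any prescribed
infinite lengths, which satisfy every formula over $B$ that holds for all
increasing tuples from the given ones. We call this \emph{extraction}.

For two formulas $\varphi,\theta$, let $R(a,a';c,c')$ say that some point
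separates $a$ from $a'$ with respect to $\varphi$, and also $c$ from $c'$
with respect to $\theta$.

\begin{lemma}\label{LEM:NOGRID}
There are no infinite sequences $(a_i)$ and $(c_j)$ in $\Uf$ such that
$R(a_i,a_{i'};c_j,c_{j'})$ holds for all $i<i'$ and $j<j'$.
\end{lemma}

\begin{proof}
By extraction we may take the sequences mutually indiscernible. Neither is
indiscernible over a point that witnesses $R(a_1,a_2;c_1,c_2)$. This
contradicts (D2).
\end{proof}

\subsection{Generically stable types}

Let $M$ be a small elementary substructure of $\Uf$. A complete type
$p(x)$ over $\Uf$ is \emph{generically stable} over $M$ if it is definable
over $M$ and finitely satisfiable in $M$. The first condition means that
for each $\theta$ the set $\{c:\theta(x;c)\in p\}$ is definable over $M$.
In particular $p$ is invariant under the automorphisms fixing $M$.

Let $B\supseteq M$. A point is \emph{generic over $B$} if it realizes the
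restriction $p|B$. A sequence is \emph{independent over $B$} if each term
is generic over $B$ and the earlier terms. Independent $n$-tuples are the
realizations of $p^{(n)}|B$ for a type $p^{(n)}$ over $\Uf$. Under (D1) the
following facts are standard \cite[Section 2.2]{Sim}.
\begin{enumerate}
\item[(G1)] Independence does not depend on the order of the terms, and
each $p^{(n)}$ is generically stable over $M$.
\item[(G2)] For each $\theta$ there is a $K$ such that, for every $c$ and
every independent sequence, all but at most $K$ terms agree with $p$ on
the formula $\theta(x;c)$.
\item[(G3)] The type $p$ is the only $M$-invariant extension of $p|M$ to
$\Uf$. If $q$ is any $M$-invariant type over $\Uf$, $x$ realizes $p|B$,
and $b$ realizes $q|Bx$, then $x$ realizes $p|Bb$.
\end{enumerate}
By (G1), the statements (G2) and (G3) apply to $p^{(n)}$ as well.

\section{Dimension one}\label{MAIN}

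\subsection{The main theorem}

\begin{theorem}\label{THM:MAIN}
Let $\CC$ be a dp-minimal class of structures, let $\varphi(x;y)$ be a
formula in which $x$ is a single variable, and let $\eps>0$. There is a
constant $C$ such that, in every member of $\CC$, the points have at most
$CN^{1+\eps}$ traces on any set of $N\ge1$ parameters.
\end{theorem}

The length of $y$ is arbitrary. A pair of formulas with $t$-grids can be
merged into one formula with $t^2$ traces on $2t$ parameters. So the
theorem characterizes dp-minimality, and it shows a gap.

\begin{corollary}\label{COR:GAP}
For any class of structures, the supremum of the VC densities of the
formulas $\varphi(x;y)$ with a single variable $x$ is either at most $1$
or at least $2$. The first case occurs if and only if the class is
dp-minimal.
\end{corollary}

\begin{example}\label{EXA:PLANE}
Let the rows be the flags of a finite projective plane, and let the
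columns be its points and lines. A flag is joined to its two elements.
The exponent is $3/2$, and the adjacency relation has no $2$-grid with
points on one axis and lines on the other. But the relation ``the line of
the flag $x$ passes through $a$'' is definable with quantifiers. If
$a_1,\dots,a_t,c_1,\dots,c_t$ are in general position, then flags on the
lines $a_ic_j$ form a $t$-grid for this relation.
\end{example}

\begin{remark}
The term $\eps$ cannot be dropped. Take regular graphs whose degrees and
girths both tend to infinity, with girth greater than the degree, and
subdivide each edge once. The resulting class is nowhere dense, hence
dp-minimal. The subdividing vertices have superlinearly many traces on the
original vertices.
\end{remark}

\subsection{The crossing graph}

Our first lemma is about arbitrary set systems. It uses the order
shattering of Anstee, R\'onyai and Sali \cite{ARS}. Random sampling is used
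for a similar purpose in \cite{DEMMPT,DMMPT}.

\begin{lemma}\label{LEM:CROSS}
Let $d\ge2$, $\eps>0$ and $\kappa=\eps/(2d)$, and let $N$ be large. Suppose
that $\FF$ consists of at least $N^{1+\eps}$ subsets of an $N$-element set
$A$, and has VC-dimension at most $d$. Then there is a nonempty bigraph
$(U,W,E)$, with $U,W$ disjoint subsets of $A$ and
$|E|\ge N^{3\kappa/2}|U\cup W|$, in which every edge $uw$ has sets
$F_{\sigma\tau}\in\FF$ $(\sigma,\tau\in\{0,1\})$ such that
\begin{enumerate}
\item[\rm(i)] $u\in F_{\sigma\tau}$ if and only if $\sigma=1$, and
$w\in F_{\sigma\tau}$ if and only if $\tau=1$;
\item[\rm(ii)] the four sets agree on $U\setminus\{u\}$;
\item[\rm(iii)] for each $\sigma$, the sets $F_{\sigma0}$ and $F_{\sigma1}$
agree on $W\setminus\{w\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $L=\log^2N$, and number $A$ by $1,\dots,N$ at random. Fix $j\ge2$ and
two members of $\FF$. Given that they differ at $m$ positions below $2j$,
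the probability that they agree at all positions below $j$ is at most
$(2/3)^m$. By the union bound we can fix a numbering such that
\begin{equation}\label{EQ:ORDER}
\text{members that agree below $j$ differ on at most $L$ elements of
$[j,2j)$.}
\end{equation}

Every nonempty family \emph{order-shatters} the empty set. A family
order-shatters a nonempty set $S$ with least element $s$ if it has a
subfamily whose members agree below $s$, such that those containing $s$
and those avoiding $s$ both order-shatter $S\setminus\{s\}$. Order-shattered
sets are shattered, and their subsets are order-shattered.

There are at least $|\FF|$ such sets. To see this by induction, split
$\FF$ into two families at the first element $s$ where its members
disagree. A set order-shattered by either family is order-shattered by
$\FF$, and all its elements exceed $s$. If $S$ is order-shattered by both,
then $\FF$ also order-shatters $S\cup\{s\}$.

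Consider the graph of order-shattered pairs. It has at least $N^{1+\eps}$
cliques of size at most $d$. A graph of degeneracy $D$ has at most
$1+N(D+1)^{d-1}$ such cliques. So our graph has a subgraph, on $v$ vertices
say, with minimum degree at least $N^{2\kappa}$. Each of its edges $u<w$
has four sets satisfying (i), which all agree below $u$, and such that
$F_{\sigma0},F_{\sigma1}$ agree below $w$.

Choose dyadic intervals $I,J$, possibly equal, such that
$\Omega(vN^{2\kappa}/L)$ of these edges have $u\in I$ and $w\in J$. By
\eqref{EQ:ORDER}, for each such edge at most $3L$ elements of $I$ can
violate (ii), and at most $2L$ elements of $J$ can violate (iii). Put each
of the $v$ vertices independently into $U$ with probability $1/(10L)$ if it
is in $I$, and into $W$ with probability $1/(10L)$ if it is in $J$, but
never into both. An edge has $u\in U$, $w\in W$ and satisfies (ii) and
(iii) with probability at least $1/(200L^2)$. Some choice therefore keeps
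$\Omega(vN^{2\kappa}/L^3)$ edges.
\end{proof}

\subsection{Expansion}

A graph with $n$ vertices and edge set $E$ is \emph{tight} if
$|E|\ge n^{1+\kappa}$ and any $m$ of its vertices span at most
$|E|(m/n)^{1+\kappa}$ edges. In Lemma \ref{LEM:CROSS}, pass to a subgraph
maximizing $|E|/n^{1+\kappa}$. This ratio is at least $N^{\kappa/2}$, so
the subgraph is tight and $n\to\infty$ as $N\to\infty$. Tight graphs expand
in the following sense, as in the work of Kostochka and Pyber \cite{KP}.
We write $\mu$ for the uniform probability measure on $E$.

\begin{lemma}\label{LEM:EXPAND}
Let $E'$ be a set of edges in a tight graph, with $\mu(E')\ge\beta>0$.

{\rm(a)} If $E'$ is partitioned so that every vertex is incident with at
most $t$ classes, then some class has measure at least
$(\beta/t)^{1+1/\kappa}$.

{\rm(b)} Split each vertex into at most $t$ vertices, distributing its
edges in $E'$ among them. For every $r\ge0$, the resulting graph has a ball
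of radius $r+1$ whose edges have measure at least
$(\beta/2t)^{1+1/\kappa}\,n^{-(1+\kappa)^{-r}}$.
\end{lemma}

\begin{proof}
(a) A class $Q$ is incident with at least $n\mu(Q)^{1/(1+\kappa)}$
vertices. If the largest class has measure $h$, then
$t\ge\sum_Q\mu(Q)^{1/(1+\kappa)}\ge\beta h^{-\kappa/(1+\kappa)}$.

(b) The split graph has a subgraph of minimum degree at least
$\beta|E|/(tn)$. Let $b_jn$ be the number of vertices in the ball of radius
$j$ about a fixed vertex of this subgraph, and put $\lambda=\beta/2t$. The
ball of radius $j+1$ spans edges of measure at least $\lambda b_j$. By
tightness, it spans edges of measure at most $b_{j+1}^{1+\kappa}$. Starting
from $b_0=1/n$, induction gives
$b_j\ge\lambda^{1/\kappa}n^{-(1+\kappa)^{-j}}$.
\end{proof}

\subsection{Cells}

Suppose from now on that Theorem \ref{THM:MAIN} fails for $\CC$, $\varphi$
and $\eps$. Let $k$ be the length of $y$. We may assume that the language
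consists of the finitely many symbols in $\varphi$. The VC-dimension of
$\varphi$ is bounded on $\CC$, since a shattered set of $2t$ parameters
gives a $t$-grid. We thus obtain a sequence of members of $\CC$ and tight
bigraphs of parameters in them, with the number of vertices tending to
infinity.

Take an ultraproduct over a nonprincipal ultrafilter. It gives a dp-minimal
structure $\Mf$ and a tight bigraph $(U,W,E)$, whose number $n$ of vertices
is an infinite nonstandard integer. Each edge has four points, its
\emph{corners}, whose traces satisfy (i)--(iii) of Lemma \ref{LEM:CROSS}.
We embed $\Mf$ elementarily in a sufficiently saturated $\Uf$.

All sets of edges and vertices below, and all choices made for them, are
\emph{internal}: they are ultraproducts of finite objects. So Lemma
\ref{LEM:EXPAND} and (V1)--(V3) apply to them. Exponents such as
$\gamma,\eta$ are standard positive reals. For a set $V$ of vertices on one
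side, let $\nu(V)$ be the measure of the edges incident with $V$. A single
vertex has measure at most $n^{-\kappa}$.

A set is \emph{small} if its measure is at most $n^{-\gamma}$ for some
$\gamma>0$, and \emph{large} otherwise. Finite unions of small sets are
small. By countable saturation, the intersection of a decreasing sequence
of large sets contains a large set.

Let $E'$ be a large set of edges. A \emph{$\gamma$-marking} of $E'$ assigns
to each $e\in E'$ a nonempty set $X_e$ of its corners, with the following
property. If $v$ is an endpoint of $e$, then among the vertices incident
with $E'$ on the same side as $v$, those not separated from $v$ by any
point of $X_e$ have measure at most $n^{-\gamma}$. A marking restricts to a
marking of any large subset.

Taking all four corners gives a $\kappa$-marking of $E$. Indeed, for each
endpoint $v$, two corners differ at $v$ and agree at every other vertex
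$v'$ on its side. One of the two separates $v$ from $v'$.

In the next lemma it is essential that $\eta$ does not depend on $\theta$.
The proof combines dependent random choice with (D2) for tuples.

\begin{lemma}\label{LEM:CELL}
Let $(X_e)$ be a $\gamma$-marking of a large set $E'$, and put
$\eta=\gamma/(16k)$. Let $\theta(x;z)$ be any formula, and let $Z$ be an
internal set of at most $n^\eta$ parameters for $\theta$. Suppose that for
each $e\in E'$, all points of $X_e$ have the same $\theta$-trace on $Z$.
Then this trace is constant on a large subset of $E'$.
\end{lemma}

\begin{proof}
Partition $E'$ into \emph{cells} according to the trace. Consider the
vertices incident with more than $\log n$ cells. If the edges of $E'$
avoiding these vertices form a large set, then Lemma \ref{LEM:EXPAND}(a)
gives a large cell. Otherwise there is a large set $V$ of such vertices on
one side. We show that this is impossible.

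Fix $v\in V$, and consider the traces of the cells at $v$. Choose
$c_1\in Z$ on which they are not all equal. Set aside a trace $T_1$ taking
the less frequent value at $c_1$, and repeat with the traces taking the
other value. This gives a sequence with $T_i(c_i)\ne T_j(c_i)$ for $i<j$.
Keep at least half of its terms, so that $T_i(c_i)$ is constant. Then
$T_j(c_i)\ne T_j(c_j)$ for $i<j$.

Thus, for some infinite $m\le\log n$, every $v\in V$ has incident edges
$e_1(v),\dots,e_m(v)\in E'$ and parameters $c_1(v),\dots,c_m(v)\in Z$ such
that
\begin{equation}\label{EQ:SEP}
\text{every point of $X_{e_j(v)}$ separates $c_i(v)$ from $c_j(v)$, for
$i<j$.}
\end{equation}

Put $\ell=2k+1$. For a set $J$ of $2\ell$ indices, partition $V$ according
to the tuple $(c_j(v))_{j\in J}$. There are at most
$n^{2\ell\eta}\le n^{3\gamma/8}$ classes. Those of measure less than
$n^{-\gamma/2}$ have total measure at most $n^{-\gamma/8}$. There are at
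most $(\log n)^{2\ell}$ choices of $J$, and $V$ is large. So there is a
vertex $v_0\in V$ whose class $V_J$ has measure at least $n^{-\gamma/2}$
for every $J$. Write $c_j=c_j(v_0)$.

Let $J=\{i_1<j_1<\dots<i_\ell<j_\ell\}$ and $v\in V_J$. By \eqref{EQ:SEP}
and the marking property, the relations
\begin{equation}\label{EQ:R}
R(v,v';c_{i_b},c_{j_b})\qquad(b=1,\dots,\ell)
\end{equation}
hold for all $v'\in V_J$ outside a set of measure $\ell n^{-\gamma}$. We
can therefore choose greedily an infinite sequence $v_1,v_2,\dots$ in $V_J$
such that \eqref{EQ:R} holds for $(v,v')=(v_s,v_{s'})$ whenever $s<s'$.

The existence of each finite initial segment of such a sequence is a
first-order property of $(c_j)_{j\in J}$, and it holds for every $J$. By
extraction in $\Uf$, we obtain an indiscernible sequence with the same
property, consisting of $\ell$ consecutive infinite blocks. These blocks
are mutually indiscernible. Let $J$ consist of the first two terms of each
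block, and choose a corresponding infinite sequence $(v_s)$ in $\Uf$.

The tuple $(v_s,v_{s'})$ consists of $2k$ points. By (D2), some block is
indiscernible over it. For $s<s'$, we then have $R(v_s,v_{s'};c,c')$ for
all increasing pairs $c,c'$ in that block. By Ramsey's theorem, the same
block works for all pairs in an infinite subsequence of $(v_s)$. This
contradicts Lemma \ref{LEM:NOGRID}.
\end{proof}

We use the lemma first to select one corner of each edge, and then to
concentrate the selected corners on one type.

\begin{lemma}\label{LEM:CORNER}
There are a large set $E_1\subseteq E$, corners $x_e$ $(e\in E_1)$, and
values $\sigma_U,\sigma_W\in\{0,1\}$ with the following properties.

{\rm(a)} The sets $\{x_e\}$ form a $\gamma$-marking of $E_1$ for some
$\gamma>0$.

{\rm(b)} Let $S\in\{U,W\}$, and let $v\in S$ be incident with $E_1$. Then
$\varphi(x_e;v)\ne\sigma_S$ for every $e\in E_1$ at $v$, and the set of all
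$e\in E_1$ with $\varphi(x_e;v)\ne\sigma_S$ is small.
\end{lemma}

\begin{proof}
Start with the $\kappa$-marking by four corners, and let
$\eta=\kappa/(16k)$. By (V1) there is a set $Z\subseteq U$ of size at most
$n^\eta$ such that points with the same trace on $Z$ differ on a subset of
$U$ of measure at most $n^{-\eta/2}$. Delete the edges incident with $Z$,
which form a small set. The four corners of each remaining edge agree on
$Z$. Lemma \ref{LEM:CELL} gives a large set of edges all of whose corners
have the same trace on $Z$.

Let $x^*$ be one of these corners. Keeping at least half of the edges, we
may assume that $\varphi(x^*;u)$ has one value $\sigma_U$ at all their
endpoints $u\in U$. For each edge $uw$, retain the two corners with
$\varphi(x;u)\ne\sigma_U$. Each of them takes the value $\sigma_U$ at all
the remaining vertices in $U$, except for a set of measure at most
$n^{-\eta/2}$. The two corners differ at $w$ and agree on the rest of $W$.
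So they form an $(\eta/2)$-marking.

Repeat the argument with $W$ in place of $U$, starting from this marking.
We obtain $\sigma_W$ and a single corner $x_e$ for each edge in a large
set. For some $\gamma>0$ and each side $S$, the point $x_e$ takes the value
$1-\sigma_S$ at the endpoint of $e$ in $S$, and the value $\sigma_S$ at the
remaining vertices in $S$ outside a set of measure $n^{-\gamma}$. This
gives (a).

By Markov's inequality, the remaining vertices $v\in S$ for which the edges
with $\varphi(x_e;v)\ne\sigma_S$ have measure greater than $n^{-\gamma/2}$
form a small set. Deleting the edges at these vertices gives (b).
\end{proof}

\begin{lemma}\label{LEM:TYPE}
There are a large set $E_2\subseteq E_1$, a countable $M\prec\Mf$, and a
type $p$ over $\Uf$ which is generically stable over $M$, such that

{\rm(a)} a formula with parameters in $\Mf$ belongs to $p$ if and only if
it fails at $x_e$ for only a small set of $e\in E_2$;

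{\rm(b)} every $x_e$ with $e\in E_2$ is generic over $M$.
\end{lemma}

\begin{proof}
Let $\eta=\gamma/(16k)$, with $\gamma$ from Lemma \ref{LEM:CORNER}. Fix a
formula $\theta(x;z)$ and a large set $E'\subseteq E_1$. By (D1) and (V2),
there are at most $n^\eta$ parameters $c$ such that every set
$\{e\in E':\theta(x_e;c')\}$, with $c'$ in $\Mf$, differs by a small set
from the corresponding set for one of them. Apply Lemma \ref{LEM:CELL} to
these parameters. We obtain a large subset of $E'$ on which every instance
of $\theta$ is constant outside a small set.

Do this successively for the countably many formulas, and take a large set
$E^*$ inside the intersection. The formulas over $\Mf$ that fail on only a
small part of $E^*$ form a complete type $p$.

Every instance of a formula has relative measure in $E^*$ infinitesimally
close to $0$ or $1$. By (V3), for each $\theta$ there is a standard finite
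list of points such that $\theta(x;c)\in p$ if and only if a majority of
the list satisfies $\theta(x;c)$. Let $M\prec\Mf$ be countable and contain
all these lists. The majority rules extend $p$ to a complete type over
$\Uf$ which is definable over $M$ and finitely satisfiable in $M$.

Finally, impose the countably many formulas of $p|M$ one after another.
Each removes a small set of edges, so there is a large $E_2\subseteq E^*$
satisfying (b). Property (a) passes from $E^*$ to $E_2$.
\end{proof}

\subsection{Dependence between generic points}

In this subsection, $p$ is any type of points which is generically stable
over a countable model $M$ in the dp-minimal structure $\Uf$. The first
lemma is a form of the principle that dp-minimal types have weight one,
due to Onshuus and Usvyatsov \cite{OU}. We prove the version we need, in
which the base set is arbitrary.

\begin{lemma}\label{LEM:WEIGHT}
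Let $B\supseteq M$, and let $c$ be a tuple. Suppose that $x$ is generic
over $B$ and $y$ is generic over $Bc$. Then $x$ is generic over $Bc$ or
over $By$.
\end{lemma}

\begin{proof}
Suppose not. Choose formulas $\theta,\chi$ over $B$ such that $\theta(x;c)$
and $\chi(x;y)$ hold, while $\theta(\cdot\,;c)$ and $\chi(\cdot\,;y)$ are
not in $p$.

Let $K$ be the largest length of an independent tuple over $B$ all of whose
terms satisfy $\theta(\cdot\,;c')$, for some $c'$ with the same type as $c$
over $B$. It is positive, and it is finite by (G2). By extraction, there is
a sequence $(\bar x_i,c_i)$, indiscernible over $B$ and of length greater
than $|B|$, such that each pair attains this maximum and the concatenation
of the $\bar x_i$ is independent over $B$.

No point $x'$ generic over $B$ satisfies $\theta(x';c_i)$ for all $i$.
Indeed, by (G2) for $p^{(K)}$, each formula in $p^{(K)}|Bx'$ fails for only
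finitely many $\bar x_i$. So some $\bar x_i$ is independent over $Bx'$.
Then $(x',\bar x_i)$ would contradict the choice of $K$.

Let $(y_j)_{j\ge0}$ be independent over $B$ and all the $c_i$. Since $p$ is
invariant, $(c_i)$ and $(y_j)$ are mutually indiscernible over $B$, and
$(c_0,y_0)$ has the same type over $B$ as $(c,y)$. Choose $x'$ such that
$(x',c_0,y_0)$ has the same type over $B$ as $(x,c,y)$.

By the previous claim, $(c_i)$ is not indiscernible over $Bx'$. By (G1),
$\chi(x';y')$ fails when $y'$ is generic over $Bx'$. By (G2), it therefore
fails for almost all $y_j$, although it holds for $y_0$. So $(y_j)$ is not
indiscernible over $Bx'$ either. This contradicts (D2).
\end{proof}

Call two points generic over $M$ \emph{dependent} if they are not
independent over $M$. This relation is symmetric by (G1).

\begin{corollary}\label{COR:TRANS}
Dependence is transitive.
\end{corollary}

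\begin{proof}
Suppose that $x$ is dependent on both $y$ and $z$. If $y,z$ were
independent, then Lemma \ref{LEM:WEIGHT} with $B=M$ and $c=z$ would give a
contradiction.
\end{proof}

The next lemma lets dependence pass through a parameter. It does not follow
directly from the previous one, because a parameter is a tuple and need not
have weight one.

\begin{lemma}\label{LEM:LINE}
If $\psi(x;a)\notin p$, then there is no infinite sequence of points
satisfying $\psi(x;a)$ in which every two terms are independent over $M$.
\end{lemma}

\begin{proof}
Suppose that $(x_i)_{i\ge1}$ is such a sequence. By extraction we may take
it indiscernible over $Ma$. By (G2) it is not independent. Let $m\ge2$ be
the largest number such that $x_1,\dots,x_m$ are independent over $M$, and
put $B=M\cup\{x_4,\dots,x_{m+1}\}$. Then
\begin{equation}\label{EQ:TRIANGLE}
\text{any two of $x_1,x_2,x_3$ are independent over $B$, but the three are
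not.}
\end{equation}

We next place two copies of the sequence in general position. Let $q$ be an
$M$-invariant extension to $\Uf$ of the type of $(a,(x_i))$ over $M$; a
finitely satisfiable extension will do. Let $(a',I)$ realize $q|B$, and let
$(b',J)$ realize $q|Ba'I$. Write $I=(u_i)$ and $J=(w_j)$. By (G3), the
restriction of $q$ to any two terms of the sequence is $p^{(2)}$. Both
parts of (G3) now give the following:
\begin{itemize}
\item any two terms of $I$ are independent over $Bb'J$;
\item any two terms of $J$ are independent over $Ba'I$.
\end{itemize}
Moreover $\psi(u_i;a')$ and $\psi(w_j;b')$ hold for all $i,j$, and neither
$\psi(\cdot\,;a')$ nor $\psi(\cdot\,;b')$ is in $p$. Since $p$ is
definable, extraction preserves all these conditions. So we may assume that
$I$ and $J$ are mutually indiscernible over $Ba'b'$.

The points $u_1,w_1$ are independent over $B$. Choose $z$ such that
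$(u_1,w_1,z)$ has the same type over $B$ as $(x_1,x_2,x_3)$. By (D2), one
of $I,J$ is indiscernible over $Ba'b'z$. The conditions above and
\eqref{EQ:TRIANGLE} are symmetric, so we may assume that it is $I$. We
apply Lemma \ref{LEM:WEIGHT} three times.

First take the base $Bw_1$. The point $z$ is generic over it, and $u_1$ is
generic over $Bw_1b'$. By \eqref{EQ:TRIANGLE}, $z$ is not generic over
$Bw_1u_1$. Hence $z$ is generic over $Bw_1b'$, and in particular over
$Bb'$.

Next take the base $Bu_1$. The point $w_1$ is generic over it. It is not
generic over $Bu_1b'$, because $\psi(w_1;b')$ holds, and it is not generic
over $Bu_1z$, by \eqref{EQ:TRIANGLE}. Hence $z$ is not generic over
$Bb'u_1$. Since $I$ is indiscernible over $Bb'z$, the point $z$ is not
generic over $Bb'u_2$ either.

Finally take the base $Bb'$. The point $z$ is generic over it, but not over
$Bb'u_1$ or $Bb'u_2$. Since $u_2$ is generic over $Bb'u_1$, this
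contradicts Lemma \ref{LEM:WEIGHT}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{THM:MAIN}]
Take $E_2$, $M$ and $p$ from Lemma \ref{LEM:TYPE}. Let $\gamma$ be as in
Lemma \ref{LEM:CORNER}, and put $\eta=\gamma/(16k)$.

The condition that $\varphi(\cdot\,;a)$, or its negation, is not in $p$ is
definable in $a$. So Lemma \ref{LEM:LINE} and compactness give a standard
integer $t$ and a symmetric formula $\chi(x,x')\notin p^{(2)}$ over $M$
with the following property. If $t$ points, not necessarily distinct, all
disagree with $p$ on the same formula $\varphi(x;a)$, then two of them
satisfy $\chi$.

By Lemmas \ref{LEM:CORNER}(b) and \ref{LEM:TYPE}(a), the points $x_e$ on
the edges of $E_2$ at a vertex $v$ all disagree with $p$ on
$\varphi(x;v)$. In particular $\chi(x_e,x_e)$ holds for every $e\in E_2$.
At each vertex, choose a maximal set of edges of $E_2$ no two of whose
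points satisfy $\chi$. It has fewer than $t$ members. Assign every edge of
$E_2$ at this vertex to a member to which it is related by $\chi$, and
split the vertex according to this assignment. If two edges are adjacent in
the split graph, then their points are joined by a $\chi$-chain of length
two consisting of points generic over $M$.

Fix a standard $r$ with $(1+\kappa)^{-r}<\eta$. By Corollary
\ref{COR:TRANS}, the ends of a $\chi$-chain of generic points of length at
most $4r+6$ are dependent. By compactness, all such pairs of ends satisfy
one formula $\theta(x;z)\notin p^{(2)}$ over $M$. It follows that
\begin{equation}\label{EQ:BALL}
\text{$\theta(x_e;x_f)$ holds whenever $e,f$ lie in a ball of radius $r+1$}
\end{equation}
in the split graph. On the other hand, for each $f\in E_2$ the point $x_f$
is generic over $M$, so $\theta(x;x_f)\notin p$. Thus
\begin{equation}\label{EQ:SMALL}
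\{e\in E_2:\theta(x_e;x_f)\}\ \text{is small for every $f\in E_2$.}
\end{equation}

By Lemma \ref{LEM:EXPAND}(b), every set consisting of at least half of the
edges of $E_2$ contains edges of total measure at least $n^{-\eta}$ in one
ball of radius $r+1$. Remove such sets one after another, until less than
half of $E_2$ remains. This takes at most $n^\eta$ steps, and the removed
edges form a large set $E_3$. Choose an edge $f$ from each removed set, and
let $Z$ consist of the corresponding points $x_f$.

By \eqref{EQ:BALL}, every $e\in E_3$ satisfies $\theta(x_e;z)$ for some
$z\in Z$. By Lemma \ref{LEM:CELL}, the $\theta$-trace of $x_e$ on $Z$ is
constant on a large subset of $E_3$. So $\theta(x_e;z)$ holds on a large
set for a single $z\in Z$. This contradicts \eqref{EQ:SMALL}.
\end{proof}

\section{Regularity partitions}\label{REG}

We return to bigraphons, with the terminology of \cite{LSz}. A bigraphon
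$(J_1,J_2,W)$ is \emph{pure} if the $L_1$ distances between rows and
between columns make $J_1$ and $J_2$ complete separable metric spaces on
which the measures have full support. Every bigraphon is weakly isomorphic
to a pure one.

Let $\CC$ and $\varphi$ be as in Theorem \ref{THM:MAIN}. Let $\PP$ consist
of the finite bigraphs defined by $\varphi$ on a list of points and a list
of parameters from a member of $\CC$, with repetitions allowed. This is a
hereditary property.

\begin{corollary}\label{COR:DIM}
For every $\eta>0$ there is a constant $C$ with the following property. If
a pure bigraphon $(J_1,J_2,W)$ is a limit of members of $\PP$, then $J_1$
has at most $C\eps^{-1-\eta}$ points mutually at distance at least $\eps$,
for all $0<\eps<1$. In particular, $J_1$ has packing dimension at most $1$.
\end{corollary}

\begin{proof}
The VC-dimension is bounded on $\PP$, so $W$ is $0$-$1$ valued almost
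everywhere by \cite[Theorem 4.1]{LSz}. Suppose that $m\ge2$ points of $J_1$
are mutually at distance at least $\eps$. Choose a random row from the ball
of radius $\eps/4$ about each, and choose $N=\lceil4\eps^{-1}\ln m\rceil$
random columns. Two of the rows agree on all these columns with probability
at most $(1-\eps/2)^N\le m^{-2}$. So with positive probability all $m$
traces are distinct.

Some bigraph with $m$ distinct rows and $N$ columns therefore has positive
induced density in $W$, and hence belongs to $\PP$. By Theorem
\ref{THM:MAIN}, $m=O\bigl((\eps^{-1}\ln m)^{1+\eta/2}\bigr)$, which implies
the claimed bound.
\end{proof}

A partition $\QQ$ of a graphon $W$ is \emph{ultra-strong with error $\eps$}
if $\|W-W_\QQ\|_1\le\eps$, where $W_\QQ$ is obtained by averaging $W$ over
the products of classes.

\begin{corollary}\label{COR:REG}
Let $\varphi(x;y)$ define graphs on the points of the members of a
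dp-minimal class. For every $\eta>0$ there is a constant $C$ such that
every finite induced subgraph of these graphs, and every limit of such
subgraphs, has an ultra-strong partition with error $\eps$ into at most
$C\eps^{-1-\eta}$ classes, for all $0<\eps<1$.
\end{corollary}

\begin{proof}
Pass to the pure graphon $(J,W)$. By Corollary \ref{COR:DIM}, the Voronoi
cells of a maximal $(\eps/4)$-separated set form a partition $\QQ$ of the
required size, whose classes have diameter at most $\eps/2$. As in
\cite{FPS}, choose $x,y$ at random, and then $x',y'$ at random from their
classes. We have
\[
\|W-W_\QQ\|_1\le{\sf E}|W(x,y)-W(x',y)|+{\sf E}|W(x',y)-W(x',y')|\le\eps.
\qedhere
\]
\end{proof}

The exponent in Corollary \ref{COR:REG} does not depend on the formula. It
is best possible, as the half graph shows.

We have settled only the first case of the relation between dimension and
grids. Define $m$-dimensional grids using $m$ formulas, and allow the row
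variable $x$ to be a tuple. The largest $m$ for which some $m$ formulas
have arbitrarily large grids is the \emph{dp-rank} of $x$. The natural
general statement, which goes back to the questions in \cite{ADHMS,KOU}, is
the following. We have not proved it.

\begin{conj}
If $x$ has dp-rank $m$, then for every formula $\varphi(x;y)$ the rows have
at most $N^{m+o(1)}$ traces on $N$ parameters.
\end{conj}

\end{document}
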